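\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}

\title[Calabi-Yau varieties in rationally connected families]{Finiteness of Calabi-Yau varieties in rationally connected families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bN}{{\mathbf N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
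\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the Calabi-Yau varieties of a given dimension which occur as the general fibre of a morphism from a rationally connected variety, of any dimension, form a bounded family. In particular, general zero loci and degeneracy loci of all ranks, in all rationally connected varieties together, give finitely many deformation types of Calabi-Yau manifolds in each dimension.
\end{abstract}

\maketitle

\section{\bf Introduction}

The standard way to produce a Calabi-Yau variety is to fix an ambient space and a shape for the equations, and to take the coefficients general. Weighted complete intersections \cite{Fletcher}, toric complete intersections \cite{BB}, Pfaffian and determinantal loci, and zero loci of vector bundles on flag varieties all arise in this way. Reid and Yau asked whether Calabi-Yau threefolds have finitely many topological types. This is open, and one may first ask whether such constructions can ever give infinitely many.

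Johnson and Koll\'ar \cite{JK} proved finiteness for quasismooth weighted hypersurfaces of each dimension. Chen \cite{Chen} proved it for quasismooth weighted complete intersections, using the bound on the codimension from \cite{CCC}. Borisov and Li \cite{BL} proved birational boundedness for complete intersections of base point free divisors in Fano varieties. Another line of work bounds Calabi-Yau varieties that themselves carry a fibration \cite{Gross,BDS,EFGMS}.

The constructions above have one feature in common: the total space of the family is rationally connected. We show that this alone forces finiteness. Here a Calabi-Yau variety has canonical singularities and is irreducible in the sense of the Beauville-Bogomolov decomposition (Definition \ref{defCY}). Projective manifolds with holonomy $SU(m)$ or $Sp(m/2)$ are examples.

\begin{thm}\label{main}
For every $m\ge 2$ there is a bounded set $\mathfrak B_m$ of projective varieties with the following property. Let $f\colon U\to S$ be a projective morphism whose geometric generic fibre is a Calabi-Yau variety of dimension $m$. If $U$ is rationally connected, then the general fibre of $f$ belongs to $\mathfrak B_m$. In particular, the smooth varieties among these fibres have finitely many deformation types.
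\end{thm}

No bound is imposed on $\dim U$, and no polarization is given. It would not be enough to assume that $S$ is rationally connected, as the products of K3 surfaces with $\bP^1$ show.

\begin{cor}\label{loci}
Let $Y$ be a projective variety, $\mathcal E$ a vector bundle on an open subset $Y^\circ\subset Y$, and $V$ a finite dimensional space of sections generating $\mathcal E$. Let $\mathcal K$ be a rationally connected closed subvariety of the total space of $\mathcal E$. For $s\in V$ let $X_s\subset Y$ be the closure of $s^{-1}(\mathcal K)$. If $X_s$ is a Calabi-Yau variety of dimension $m$ for general $s$, then $X_s\in\mathfrak B_m$ for general $s$.
\end{cor}

When $Y$ is rationally connected we may take for $\mathcal K$ the zero section, or a rank locus in a bundle of general, symmetric or skew matrices. The bound depends neither on $Y$ nor on the rank of $\mathcal E$.

The moduli space of polarized K3 surfaces of large degree is of general type \cite{GHS}. Our second result is a weaker statement of this kind which holds in all dimensions and for all subfamilies.

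\begin{thm}\label{uniruled}
The set $\mathfrak B_m$ can be chosen so that the conclusion of Theorem \ref{main} also holds whenever $U$ is uniruled, $\dim S>0$, and $f$ has maximal variation.
\end{thm}

To prove these theorems we descend the family to its field of moduli. The bound of Hu, Liu and Shen \cite{HLS} on Hodge ranks then controls the dimension of the base. In the main case, the minimal model program leads to a rationally connected variety $U$ on which $f$ is defined by a multiple of $-K_U$. Birkar \cite{Bir23} proved that such $U$ are bounded in codimension one. This does not bound the fibres, because the multiple might be large. For Halphen pencils it is arbitrarily large (Example \ref{halphen}). Most of the paper is spent on showing that this cannot happen when the fibres have no irregularity.

\begin{thm}\label{free}
For every $d$ there is a positive integer $N$ with the following property. Let $U$ be a rationally connected projective variety of dimension $d$ with canonical singularities. Assume that $-K_U$ is semiample and defines a contraction $f\colon U\to M$ of maximal variation, with $\dim M>0$, whose general fibre $Z$ has $H^1(Z,\cO_Z)=0$. Then $|-NK_U|$ is base point free.
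\end{thm}

The theorems as stated use three recent preprints: \cite{HLS}, the boundedness theorem of F.~Xu \cite{Xu}, and the finiteness of fundamental groups in \cite{FGSW}. The first two rest on the existence of good minimal models \cite{OAI1,HJL}. Without any of these we still obtain Theorem \ref{betti}. It shows, for example, that the simply connected smooth fibres in Theorem \ref{main} with $b_m\le b$ are bounded up to flops. The question of Reid and Yau for Calabi-Yau manifolds that lie in no family as above remains open.

\section{\bf Preliminaries and notations}

We work over $\bC$ and use \cite{KM,BCHM} freely. The geometric generic fibre of a family is isomorphic, as an abstract scheme, to a very general fibre. So we also apply results over $\bC$ to varieties over the algebraic closure of a function field. A variety is rationally connected, or uniruled, if a smooth projective model is. A set of projective varieties is \emph{bounded} if its members have embeddings of bounded dimension and degree. It is \emph{bounded in codimension one} if its members are isomorphic in codimension one to normal varieties in a bounded set.

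We write $a(E,X,\Delta)$ for the log discrepancy of a prime divisor $E$ over $X$, and omit $\Delta$ if it is zero. We regard a b-divisor as a function on such $E$. An $\bR$-Cartier divisor $D$ on a birational model defines the b-divisor $\overline D\colon E\mapsto\ord_ED$, which is called semiample if $D$ is. We use the negativity lemma in the following form: if a semiample b-divisor $\bN$ has trace at most $D$ on the model carrying $D$, then $\bN\le\overline D$.

\begin{defn}\label{defCY}
A \emph{Calabi-Yau variety} is a projective variety $X$ of dimension at least two, with canonical singularities and $K_X\sim_\bQ0$, which has a quasi-\'etale cover that is an irreducible Calabi-Yau or irreducible symplectic variety in the sense of \cite{HP}.
\end{defn}

We need only three properties of such an $X$.
\begin{enumerate}
\item[(C1)] The group $\pi_1^{\text{\'et}}(X_{\rm reg})$ is finite \cite{FGSW}. For smooth $X$ this is classical.
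\item[(C2)] The tangent sheaf of every quasi-\'etale cover of $X$ is stable \cite{GGK}. In particular no such cover is a nontrivial product.
\item[(C3)] Every variety of smaller dimension dominated by $X$ is rationally connected.
\end{enumerate}
Property (C3) follows from (C2) as in \cite{KL}. Indeed, a non-uniruled image of positive and smaller dimension would give a subsheaf of $\Omega^{[1]}_X$ of intermediate rank and nonnegative slope. Now use that the base of the maximal rationally connected fibration is not uniruled \cite{GrHS}.

The variation $\Var(f)$ is the least transcendence degree of an algebraically closed field over which the geometric generic fibre of $f$ is birationally defined. It is \emph{maximal} if it equals the dimension of the base. The next lemma is a form of the minimal closed field of definition of \cite{Kaw}.

\begin{lem}\label{field}
Let $X$ be a Calabi-Yau variety over the algebraic closure $\Omega$ of a function field over $\bC$.
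\begin{enumerate}
\item There is a smallest algebraically closed field $L(X)$ between $\bC$ and $\Omega$ over which $X$ is defined. An isomorphism over $\Omega$ between two models over $L(X)$ is defined over $L(X)$.
\item If $X'\to X$ is a quasi-\'etale cover, then $L(X')=L(X)$.
\item If $X$ is birational to a variety defined over an algebraically closed field $L'$ between $\bC$ and $\Omega$, then $L(X)\subset L'$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $X$ is not uniruled and has irregularity zero, its Picard and automorphism schemes have dimension zero. So divisor classes and isomorphisms descend along extensions of algebraically closed fields. Embed $X$ by a complete linear system, and take the closure of its orbit in the Hilbert scheme. The algebraic closure of the field of definition of this subvariety is $L(X)$. This proves (1).

Finite \'etale covers of $X_{\rm reg}$ descend, so $L(X')\subset L(X)$. The Galois closure of $X'\to X$ and its automorphisms are defined over $L(X')$, which gives (2).

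In (3), take a terminal minimal model $X''$ over $L'$. Then $X''_\Omega$ is isomorphic in codimension one to a terminalization of $X$. Hence $X$ is the Proj of the section ring of a divisor class on $X''_\Omega$, and this class descends to $L'$.
\end{proof}

We collect the boundedness theorems that we use.

\begin{thm}[Birkar]\label{birkar}
Fix positive integers $d,v$ and $\epsilon>0$. All pairs below are projective of dimension $d$.
\begin{enumerate}
\item {\rm\cite[Theorem 1.6, Corollary 1.8]{Bir23}} The rationally connected $X$ admitting an $\epsilon$-lc pair $(X,B)$ with $K_X+B\sim_\bQ0$ are bounded in codimension one. For rationally connected klt pairs with $K_X+B\sim_\bQ0$ and coefficients of the form $1-1/e$, a fixed multiple of $K_X+B$ is linearly trivial.
\item {\rm\cite[Theorem 1.8]{Bir21}} There is $\tau>0$ as follows. If $(X,B)$ is $\epsilon$-lc, $B$ is $\bQ$-Cartier, $H$ is very ample, $H^d\le v$ and $H-B$ is ample, then $(X,(1+\tau)B)$ is lc.
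\item {\rm\cite{Bir24}} Let $(X,B)$ be $\epsilon$-lc, with $H$ very ample, $H^d\le v$ and $H-K_X-B$ ample. Consider birational contractions $Y\to X$ for which the crepant pullback of $B$ is effective. The varieties $Y$ form a bounded set.
\end{enumerate}
\end{thm}

Let $X$ be a projective canonical $m$-fold with $K_X\sim_\bQ0$, and let $\widetilde X$ be a resolution of its index one cover. Consider the smallest rational Hodge substructure of $H^m(\widetilde X,\bQ)$ containing $H^{m,0}$. We say that $X$ has \emph{Hodge rank at most $b$} if this substructure has dimension at most $b$, for $X$ and for all its conjugates under ${\rm Aut}(\bC)$. This holds if $b_m(\widetilde X)\le b$. The condition is unchanged under quasi-\'etale covers between canonical varieties.

\begin{thm}[{\cite[Theorem 1.1]{HLS}}, extending \cite{OAI2}]\label{rank}
There is $B_m$ such that every projective canonical $m$-fold with $K_X\sim_\bQ0$ has Hodge rank at most $B_m$.
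\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{Xu}}, with \cite{OAI1,HJL}]\label{xu}
For fixed $d$ and $N$, the projective klt pairs $(X,B)$ with $X$ rationally connected of dimension $d$ and $N(K_X+B)\sim0$ are log bounded.
\end{thm}

For a $\bQ$-divisor $L$, let $\ord_E\|L\|$ be the infimum of $\ord_EG$ over all effective $G\sim_\bQ L$.

\begin{lem}\label{approx}
Let $W$ be smooth and projective of dimension $d$, let $H_W$ be very ample, and let $L$ be a $\bQ$-divisor with $\kappa(L)\ge0$. If $pL$ is integral, there is $\Gamma\in|pL+K_W+(d+1)H_W|$ such that
\[
\ord_E\Gamma\le p\ord_E\|L\|+a(E,W)\quad\text{for every }E.
\]
\end{lem}
\begin{proof}
By uniform global generation, the base ideal of this system contains the asymptotic multiplier ideal $\mathcal J(\|pL\|)$. By subadditivity, that ideal has order at most $p\ord_E\|L\|$ along $E$. See \cite[\S11.2]{Laz} for both facts. On a log resolution $W'$ of the base ideal, the moving part of a general member is smooth. So its order along $E$ is at most $a(E,W')\le a(E,W)$.
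\end{proof}

\begin{defn}
A contraction $f\colon U\to M$ of projective varieties is \emph{admissible} if $U$ is canonical, $-K_U$ is $\bQ$-linearly equivalent to the pullback of an ample divisor, $\Var(f)=\dim M>0$, and the general fibre $Z$ has $H^1(Z,\cO_Z)=0$.
\end{defn}

For such $f$ we have the canonical bundle formula \cite{FM,Amb04,Amb05}
\begin{equation}\label{cbf}
K_U+\tfrac1r\dv\psi=f^*(K_M+B_M+\lambda_M).
\end{equation}
Here $r$ is the order of $K_Z$, $\psi$ is a rational function, $B_M$ is the discriminant, and $\lambda_M$ is the trace of the moduli b-divisor $\lambda$. On a resolution of $M$, $\lambda$ descends to a nef divisor. This divisor is big, because the variation is maximal \cite[Theorem 1.1]{Kaw}. By \cite{Amb05}, $M$ is of Fano type.

\begin{lem}\label{compl}
Let $f\colon U\to M$ be admissible, with very general fibre of Hodge rank at most $b$. Then $\dim M\le b^2$. Moreover, there are $n=n(b)$ and $D\ge0$ such that $(U,D)$ is lc and $n(K_U+D)\sim0$.
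\end{lem}
\begin{proof}
After a generically finite base change, the Hodge substructures above form a variation $\mathbb T$ of rank at most $b$. The pullback of $\lambda$ is the canonical extension of its smallest Hodge bundle. The fibres of the period map of $\mathbb T$ are algebraic, and $\lambda$ has degree zero on the closure of any curve in them. Since $\lambda$ is big, the period map is generically finite. Thus $\dim M\le b^2$.

The Galois group of the index one cover acts on $\mathbb T$ with a primitive $r$-th root of unity as an eigenvalue, so $\varphi(r)\le b$. By \cite[Theorem 3.1]{FM}, $p\lambda$ is b-Cartier for a multiple $p=p(b)$ of $r$. That theorem is stated with the middle Betti number, but its proof uses only the order of an eigenvalue of the local monodromy on $\mathbb T$. Compare \cite[Theorem 1.7]{HLS}.

Let $P\subset M$ be a prime divisor, with coefficient $1-t$ in $B_M$. Let $e$ be the multiplicity in $f^*P$ of a component dominating $P$. Then $0<t\le1/e$, and \eqref{cbf} shows that $pet$ is an integer. So $1-t=1-\rho/e$ with $\rho\in\{1/p,2/p,\dots,1\}$.

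Boundedness of complements for generalized pairs with such coefficients on varieties of Fano type \cite[Theorem 1.10]{Bir19} now applies. It gives a multiple $n=n(b)$ of $p$ and $D_M\ge0$ such that $(M,B_M+D_M+\lambda_M)$ is generalized lc and $n(K_M+B_M+D_M+\lambda_M)\sim0$. Take $D=f^*D_M$.
\end{proof}

\section{\bf Log canonical centres in a one-parameter family}

In a family, base loci can jump on a special fibre. We show that in a log smooth family of log Calabi-Yau pairs they do not jump asymptotically along the lc centres. We say that a morphism \emph{contracts} a subvariety if it lowers its dimension.

\begin{lem}\label{centre}
Let $(Y,\Delta)$ be a $\bQ$-factorial dlt pair. Let $g\colon Y\to Y'$ be a birational contraction of relative Picard number one, with $K_Y+\Delta\equiv_g0$. If an lc centre $V$ lies in $\Exc(g)$, then $g$ contracts some lc centre containing $V$.
\end{lem}
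\begin{proof}
Suppose not, and let $x\in V$ be a general point. Among $Y$ and the lc centres containing $V$, choose a minimal $F$ on which $g$ is not quasi-finite at $x$. Then $F\ne V$, and the Stein factorization $h\colon F\to F'$ of $g|_F$ is birational.

Let $(F,\Delta_F)$ be the dlt pair given by adjunction, and put $S=\lfloor\Delta_F\rfloor$. Then $S$ is the restriction of the sum of the components of $\lfloor\Delta\rfloor$ not containing $F$. Kawamata-Viehweg vanishing gives $R^1h_*\cO_F(-S)=0$. So $S$ meets the fibre $\Phi=h^{-1}(h(x))$ in a connected set. By the minimality of $F$, this set is $\{x\}$.

Let $\Gamma\subset\Phi$ be an integral curve through $x$. Then $S\cdot\Gamma>0$. Since $g$ is extremal, $S$ is ample on $\Phi$, and therefore $\dim\Phi=1$. So $R^2h_*$ vanishes on coherent sheaves near $h(x)$. It follows that the image $\mathcal I\subset\cO_\Gamma$ of $\cO_F(-S)$ has $H^1(\Gamma,\mathcal I)=0$. Hence $\cO_\Gamma/\mathcal I$ has length one.

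But $F$ is smooth at $x$, and $S$ has multiplicity ${\rm codim}_FV$ there. So $V$ is a divisor on $F$. It lies in $\Exc(h)$, so it is contracted. This is a contradiction.
\end{proof}

\begin{setup}\label{setup}
Let $0\in C$ be a point of a smooth affine curve, which we shrink freely around $0$. Let $\cU\to C$ be flat and projective with klt fibres $U_t$, and let $K_\cU$ be $\bQ$-Cartier. Let $H\ge0$ be a relatively very ample divisor not containing $U_0$, and let $\cD\ge0$ satisfy $n(K_\cU+\cD)\sim0$. We assume:
\begin{enumerate}
\item[(a)] The fibres $(U_t,D_t)$ are lc. There is a fibrewise log resolution $\cW\to\cU$ of $(\cU,\cD)$ all of whose strata are smooth over $C$ with irreducible fibres.
\item[(b)] There is a rational $\beta\in(0,1)$ such that, for arbitrarily small rational $s>0$, some effective $G\sim_\bQ\cD+sH$ makes $(\cU,\beta^{-1}G)$ klt over the generic point of $C$.
\end{enumerate}
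Fix a rational number $\gamma$ with $\beta<\gamma<1$.
\end{setup}

Condition (b) is a form of the potentially klt condition of Choi and Park \cite{CP}. The next proposition carries it from the generic fibre to a neighbourhood of $U_0$.

\begin{prop}\label{nojump}
In Setup \ref{setup}, for every rational $s>0$ there are an effective $G\sim_\bQ\cD+sH$ and a rational $\epsilon\in(0,1)$ such that
\[
\bigl(\cU,\ U_0+(1-\epsilon\gamma)\cD+\epsilon G\bigr)\quad\text{is plt near }U_0 .
\]
\end{prop}
\begin{proof}
Take $G_0\sim_\bQ\cD+s_0H$ as in (b), with $s_0<s$ and without vertical components. After repeatedly blowing up lc centres on $\cW$, we may assume that the pullback of $G_0$, with its components that are lc places of $(\cU,\cD)$ removed, contains no lc centre \cite{Kol19}. These blow-ups preserve (a).

On $\cW$, raise each exceptional coefficient of the crepant boundary which is less than one to a larger number in $(0,1)$, and run the MMP over $\cU$. It contracts exactly those divisors \cite{Bir12}. It is an isomorphism at the generic point of every lc centre of the crepant pullback of $(\cU,\cD+U_0)$. We get $\pi\colon\cY\to\cU$ with $K_\cY+\Delta=\pi^*(K_\cU+\cD)$, such that $(\cY,\Delta+Y_0)$ is $\bQ$-factorial and dlt. Its lc centres are $Y_0$, the lc centres $\mathcal F$ of $(\cY,\Delta)$, and their fibres $F_0$, which are irreducible.

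Write $\pi^*G_0=G'+G''$, where $G''$ is the part supported on $\lfloor\Delta\rfloor$. Then $G'$ contains no $\mathcal F$. By (b) we have $G''\le\beta\pi^*\cD$.

Write $\pi^*H\sim_\bQ A+R$, with $A$ ample over $C$ and $R\ge0$ not containing $Y_0$. The sub-pair $(\cY,\Delta+Y_0-\pi^*\cD)$ is crepant to the plt pair $(\cU,U_0)$. So it stays sub-plt after adding $\tau R$ for some $\tau>0$. Fix a rational $\delta>0$ smaller than both $\tau(\gamma-\beta)$ and $s-s_0$.

Run the $G'$-MMP over $C$ with scaling of $A$, until $G'+\delta A$ becomes semiample. This is an MMP for the dlt pair $(\cY,\Delta+\epsilon' G')$ with $\epsilon'$ small. We show by induction that every step is an isomorphism at the generic points of all lc centres of $(\cY,\Delta+Y_0)$. The steps are crepant for this pair, so it then stays dlt with the same lc centres.

Let $g$ be the contraction of the next step. Its exceptional locus lies in $\Supp G'$, so it contains no $\mathcal F$. If $g$ contracted a fibre $F_0$, it would contract $\mathcal F$, since $g(F_0)$ is the whole fibre of $g(\mathcal F)\to C$ over $0$. For the same reason $g$ does not contract $Y_0$. Thus $g$ contracts no lc centre. By Lemma \ref{centre}, no lc centre lies in $\Exc(g)$.

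Hence there is an effective $G^\flat\sim_\bQ G'+\delta A$ on $\cY$ that contains no lc centre of $(\cY,\Delta+Y_0)$. Define $G_1\sim_\bQ\cD+(s_0+\delta)H$ by $\pi^*G_1=G^\flat+G''+\delta R$. The crepant pullback of $U_0+(1-\epsilon\gamma)\cD+\epsilon G_1$ is at most
\[
\Delta+Y_0+\epsilon G^\flat+\epsilon(\gamma-\beta)(\tau R-\pi^*\cD).
\]
For small $\epsilon$ this is a convex combination of an lc boundary and the sub-plt one above, so it is sub-plt. Add a general member of $|(s-s_0-\delta)H|_\bQ$ to $G_1$ to obtain $G$.
\end{proof}

\section{\bf A bound for the anticanonical index}

We first show that semiampleness of $-K$, on a suitable model, passes from one admissible fibre to the general fibre. We run a minimal model program in the family, as in \cite{HMX}, and follow the pattern of Shokurov's special termination. The program may extract divisors on the special fibre. The bigness of $\lambda$ is what controls their effect.

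\begin{prop}\label{deform}
In Setup \ref{setup}, assume that $U_0$ is isomorphic in codimension one to the total space of an admissible contraction $f\colon U\to M$. Then, after shrinking $C$, a finite sequence of $\cD$-negative flips and divisorial contractions leads from a small $\bQ$-factorialization of $\cU$ to a model on which $\cD$ is semiample.
\end{prop}

\begin{proof}
We may assume that $\cD+H$ is ample over $C$. Put $s_j=1/j$. By Proposition \ref{nojump}, for every rational $s>0$ a positive multiple of $\cD+sH$ is $\bQ$-linearly equivalent to $K_\cU+\Gamma_s$, where $\Gamma_s$ is big and $(\cU,U_0+\Gamma_s)$ is plt.

So we can run a $\cD$-MMP over $C$ with scaling of $H$, starting from a small $\bQ$-factorialization $\cU_1$. For each $j$, finitely many steps lead to a model $\cU_j$ on which $\cD_j+s_jH_j$ is semiample. These steps are $H$-positive, and $(\cD+sH)$-negative for $0\le s\le s_j$. Let $Y_j$ be the fibre of $\cU_j$ over $0$. Then $(\cU_j,Y_j)$ is plt, so $Y_j$ is a klt variety birational to $U_0$.

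Let $\bD_j$ and $\bH_j$ be the b-divisors defined by $D_j=\cD_j|_{Y_j}$ and $H_j|_{Y_j}$. Put $\bN_j=\bD_j+s_j\bH_j$, which is semiample. Restricting the usual inequalities for an MMP to the special fibre gives
\begin{equation}\label{mono}
0\le\bD_j\le\bD_i,\qquad \bH_i\le\bH_j,\qquad \bD_j\le\bN_j\le\bD_i+s_j\bH_i\qquad(i\le j).
\end{equation}
Hence $\bD_j$ and $\bN_j$ converge pointwise to the same b-divisor $\bL\ge0$. Put $\alpha(E)=a(E,U_0,D_0)\in\frac1n\mathbb Z_{\ge0}$. All the pairs $(Y_j,D_j)$ are crepant to $(U_0,D_0)$, so
\begin{equation}\label{disc}
a(E,Y_j)=\alpha(E)+\bD_j(E),\qquad a(E,U_0)=\alpha(E)+\bD_1(E).
\end{equation}

\begin{claim}\label{c1}
There is $c\in(0,1)$ with $\alpha(E)+\bL(E)\ge c\,a(E,U_0)$ for all $E$. Only finitely many divisors $E$ exceptional over $U_0$ satisfy $\alpha(E)+\bL(E)\le1$.
\end{claim}
\begin{proof}
Take $G=\cD+s_jH+\frac1p\dv\phi$ as in Proposition \ref{nojump}. The function $\phi$ restricts to a nonzero rational function $\phi_0$ on $U_0$. The transform of $G$ on $\cU_j$ is effective, so $\bN_j(E)\ge-\frac1p\ord_E\phi_0$. If $\alpha(E)=0$, then adjunction gives $\ord_E(G|_{U_0})\le\gamma\bD_1(E)$. Therefore
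\[
\bN_j(E)\ge(1-\gamma)\bD_1(E)=(1-\gamma)\,a(E,U_0).
\]
If $\alpha(E)\ne0$, then $\alpha(E)\ge1/n$. Since $U_0$ is klt, we get $\alpha+\bL\ge\epsilon$ for some $\epsilon\in(0,\frac12]$.

Thus every $Y_j$ is $\epsilon$-lc. It remains so with a general member $N_j$ of $|D_j+s_jH_j|_{Y_j}|_\bQ$ as boundary. Let $G_j\sim_\bQ D_0+s_jH|_{U_0}$ be the corresponding divisor on $U_0$, so that
\[
\overline{G_j}=(\bD_1+s_j\bH_1-\bN_j)+\overline{N_j}\ge0 .
\]
By \eqref{mono} and \eqref{disc} we have $a(E,U_0,G_j)\ge a(E,Y_j,N_j)\ge\epsilon$. By Theorem \ref{birkar}(2), $(U_0,(1+\tau)G_j)$ is lc for some $\tau>0$ independent of $j$. In the limit, $(1+\tau)(\bD_1-\bL)(E)\le a(E,U_0)$. This is the first assertion, with $c=\tau/(1+\tau)$.

Now let $E$ be exceptional with $\alpha(E)+\bL(E)\le1$. If $\bL(E)=\bD_1(E)$, then $a(E,U_0)\le1$, and there are finitely many such $E$. Otherwise $a(E,U_0,(1+\frac\tau2)G_j)<1$ for large $j$. The pairs $(U_0,(1+\frac\tau2)G_j)$ are $\frac\epsilon2$-lc. Any finite set of such divisors can be extracted from one of these pairs. By Theorem \ref{birkar}(3), the resulting variety has bounded Picard number. So the set has bounded size.
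\end{proof}

\begin{claim}\label{c2}
There is $j_0$ such that for $j\ge j_0$ the map $Y_{j_0}\dashrightarrow Y_j$ is an isomorphism in codimension one which identifies the restrictions of $\cD$ and of $H$.
\end{claim}
\begin{proof}
Consider one step of the MMP. On a common resolution, the difference of the two pullbacks of $\cD$ is effective. Its support contains every fibre over the image of the exceptional locus \cite[Lemma 3.39]{KM}. So if $\bD_j(E)=\bD_{j+1}(E)$, then $\cU_j\dashrightarrow\cU_{j+1}$ is an isomorphism at the generic point of the centre of $E$.

A divisor $E$ on $Y_j$ has $\alpha(E)+\bD_j(E)=1$, and this quantity does not increase with $j$. Hence each $E$ appears at most once and disappears at most once. Only the components of $D_0$ and the finitely many divisors in Claim \ref{c1} can do either. The claim follows.
\end{proof}

Put $Y=Y_{j_0}$. By Claim \ref{c2}, the trace of $\bL$ on $Y_j$ is $D_j$ for all $j\ge j_0$.

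We now use the contraction $f$. The transform $D$ of $D_0$ on $U$ is of the form $f^*D_M$ with $D_M\ge0$. We say that $E$ \emph{lies over} a prime divisor $P$ over $M$ if $\ord_E$ restricts to $e_E\ord_P$ on $\bC(M)$, with $e_E\ge1$. If $E$ lies over no $P$, the restriction is trivial. For a b-divisor $\bA$ on $M$, put $f^*\bA(E)=e_E\bA(P)$ in the first case and $f^*\bA(E)=0$ in the second.

\begin{claim}\label{c3}
We have $\bL=f^*\bA$ for a b-divisor $0\le\bA\le\overline{D_M}$. The trace of $\bA$ on every smooth projective model of $M$ lies in the closed movable cone.
\end{claim}
\begin{proof}
Choose a Cartier divisor $H'$ on $U$ that is at least the transform of $H|_{U_0}$. Negativity gives $\bN_j\le\overline{D+s_jH'}$. So $0\le\bL\le f^*\overline{D_M}$.

Let $W\to M'$ be a morphism of smooth projective models of $U$ and $M$. The traces of the $\bN_j$ on $W$ have multiples without fixed components. They are supported on a fixed divisor and converge to the trace $\bL_W$. Take a very general complete intersection curve in $M'$, and a very general complete intersection surface in its preimage. On this fibred surface $\bL_W$ is nef and vertical. By Zariski's lemma it is a combination of full fibres. So $\bL(E)/e_E$ is the same for all $E\subset W$ dominating a given divisor $P\subset M'$. As the models are arbitrary, this defines $\bA$.

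Next let $\Sigma\subset W$ be a very general complete intersection of dimension $\dim M$. Restriction to $\Sigma$ followed by pushforward to $M'$ sends the traces of the $\bN_j$ to movable divisors. It sends $\bL_W$ to $\deg(\Sigma/M')\,\bA_{M'}$.
\end{proof}

\begin{claim}\label{c4}
The b-divisor $\bA$ is semiample, and the contraction which it defines has rationally connected general fibres.
\end{claim}
\begin{proof}
Put $\alpha(P)=\min\alpha(E)/e_E$, where $E$ runs over the divisors lying over $P$. By the definition of the discriminant, this is the generalized log discrepancy of $P$ for $(M,B_M+D_M+\lambda_M)$. Put $u(P)=\alpha(P)+\ord_PD_M$. This is the generalized log discrepancy for the generalized klt pair $(M,B_M+\lambda_M)$. Negativity gives $\overline D\le\bD_1$. So Claim \ref{c1} implies
\begin{equation}\label{basec}
\alpha(P)+\bA(P)\ge c\,u(P)\quad\text{for all }P.
\end{equation}

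Let $\mathcal P$ be the set of those $P$ over which some prime divisor of $Y$ lies. All but finitely many of them are divisors on $M$. A divisor $E$ on $Y$ has $\alpha(E)+\bL(E)=1$, so
\begin{equation}\label{baseone}
\alpha(P)+\bA(P)\le1\quad\text{for }P\in\mathcal P.
\end{equation}

Choose a log resolution $M'\to M$ on which $\lambda$ descends and all members of $\mathcal P$ appear. Then $K_{M'}+B'+\lambda_{M'}\sim_\bQ0$, where $a(P,M',B')=\alpha(P)$ for every $P$. Also $a(P,M')\le\kappa\,u(P)$ for some constant $\kappa$.

Let $A$ be the trace of $\bA$ on $M'$, and let $\sigma_P$ denote Nakayama's asymptotic multiplicity \cite[Chapter III]{Nak}. Since all traces of $\bA$ are movable, we have $\bA\le\overline A$ and
\[
\sigma_P(A)\le\nu(P):=\ord_PA-\bA(P)\le u(P).
\]

Put $\theta=c/2$ and fix $0<\eta<\theta/(4\kappa)$. Let $H_{M'}$ be ample. For small $\delta>0$ there are effective $\bR$-divisors
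\[
\Lambda\sim_\bR\lambda_{M'}-2\delta H_{M'},\qquad \Gamma\sim_\bR A+\delta H_{M'},\qquad \Xi\sim_\bR(1-\theta)\delta H_{M'}
\]
such that $\ord_P\Lambda$, $\ord_P\Gamma-\nu(P)$ and $\ord_P\Xi$ are at most $\eta\,a(P,M')$ for all $P$. For $\Lambda$ this holds because $\lambda_{M'}$ is nef and big. For $\Gamma$, apply Lemma \ref{approx} with $p$ large to a $\bQ$-divisor $L$ such that $L-A$ and $A+\delta H_{M'}-L$ are ample, divide by $p$, and add a general ample divisor. We choose $\Xi$ last, and general.

Set $\Theta=B'-A+(1+\theta)\Gamma+\Lambda+\Xi$. Then $K_{M'}+\Theta\sim_\bR\theta A$. By \eqref{basec},
\begin{align*}
a(P,M',\Theta)&\ge\alpha(P)+\bA(P)-\theta\nu(P)-4\eta\,a(P,M')\\
&\ge(c-\theta-4\eta\kappa)\,u(P)>0 .
\end{align*}
On a log resolution $\mu\colon M''\to M'$, write the crepant pullback of $\Theta$ as $\Theta^+-\Theta^-$, with effective parts having no common component. Then $(M'',\Theta^+)$ is klt, $\Theta^+$ is big, and
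\[
K_{M''}+\Theta^+\sim_\bR\theta A'',\qquad A'':=\mu^*A+\theta^{-1}\Theta^-\ge0.
\]
By \cite{BCHM} this pair has a good minimal model. So the b-divisor
\[
\bA'(P)=\ord_PA''-\sigma_P(A'')
\]
is semiample. The general fibres of its contraction on the minimal model are of Fano type, hence rationally connected \cite{Zhang}.

Since $\bA\le\overline{A''}$ and the traces of $\bA$ are movable, $\bA\le\bA'$. For $P\in\mathcal P$ the coefficient of $\Theta$ along $P$ is nonnegative by \eqref{baseone}. So $\bA'(P)\le\ord_PA''=\bA(P)$. Hence the semiample b-divisor $f^*\bA'$ has trace $D_j$ on $Y_j$ for all $j\ge j_0$. Negativity gives $f^*\bA'\le\bD_j$ for these $j$, so $f^*\bA'\le\bL$. Therefore $\bA=\bA'$.
\end{proof}

\begin{claim}\label{c5}
For large $i$ we have $\bD_i=\bL$.
\end{claim}
\begin{proof}
Let $Q\sim_\bR D_{j_0}$ be the trace on $Y$ of a general member of the semiample b-divisor $\bL$. Since $\alpha+\bL>0$, the pair $(Y,Q)$ is klt, and $K_Y+Q\sim_\bR0$. For small $t>0$, the divisor $K_Y+(1+t)Q\sim_\bR tD_{j_0}$ has a birational Zariski decomposition with nef positive part $t\bL$. So the pair has a minimal model $Y^*$ by \cite[Theorem 1.1]{BH}. It is isomorphic to $Y$ in codimension one, and the transform of $D_{j_0}$ on it defines $\bL$.

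Over the base of the contraction defined by $\bL$, the transform of $H_{j_0}|_Y$ is big and movable. After further flops over this base, we may assume that it is relatively semiample. Let $\bH^*$ be its b-divisor. Then $\bL+s\bH^*$ is semiample for small $s>0$. By negativity, $\bN_j=\bL+s_j\bH^*$ for large $j$.

Fix a large $i$, and consider the affine function
\[
s\longmapsto(\bD_i+s\bH_i)-(\bL+s\bH^*).
\]
It vanishes at $s_i$. By negativity it is nonnegative at $s_{i-1}$ and $s_{i+1}$. So it is identically zero.
\end{proof}

Thus $D_i$ is semiample for large $i$. Let $g\colon Y_i\to\overline M$ be its contraction. By Claim \ref{c4}, a general fibre of $g$ is birationally fibred over a rationally connected variety, with general fibres of $f$ as fibres. It is klt, so it has $H^1(\cO)=0$. The sheaf $R^1g_*\cO_{Y_i}$ is torsion free by Koll\'ar's theorem \cite[10.15]{Kol95}, because $-K_{Y_i}$ is semiample. So it vanishes.

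Hence $H^1(Y_i,pD_i)=0$ for all sufficiently large and divisible $p$. The sections of $pD_i$ therefore lift to $\cU_i$, and $p\cD_i$ is base point free near $Y_i$.
\end{proof}

\begin{thm}\label{effective}
For all $d,b$ there is $N$ with the following property. Let $f\colon U\to M$ be admissible, with $U$ rationally connected of dimension $d$ and very general fibre of Hodge rank at most $b$. Then $|-NK_U|$ is base point free. Moreover, the general fibres of all such $f$ are bounded in codimension one.
\end{thm}
\begin{proof}
Take $n$ and $D$ from Lemma \ref{compl}. For general $B\sim_\bQ-K_U$, the pair $(U,B)$ is $\frac12$-lc. By Theorem \ref{birkar}(1) and (3), $U$ is isomorphic in codimension one to a $\bQ$-factorial klt variety $U'$ in a bounded set. The transform $D'$ of $D$ has bounded degree, and $nD'$ is integral. The Cartier index of $K_{U'}$ is bounded \cite[Lemma 2.24]{Bir19}.

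So the pairs $(U',D')$ are fibres of finitely many families $(\cU,\cD)\to T$. Call the corresponding points of $T$ \emph{good}. By Noetherian induction we may assume that $T$ is irreducible and the good points are dense, and it suffices to treat the good points of a dense open subset. After shrinking $T$ and making an \'etale base change, we may assume the following: $T$ is smooth and affine, $\cU\to T$ is flat with klt fibres, $K_\cU$ is $\bQ$-Cartier, $n(K_\cU+\cD)\sim0$, and there is a resolution $\mu\colon\cW\to\cU$ as in Setup \ref{setup}(a).

We verify (b). Choose relatively very ample divisors $H_\cW$ and $H$ such that $\mu^*H\sim K_\cW+(d+1)H_\cW+R$ with $R\ge0$. After shrinking $T$, there is $\kappa$ such that
\[
\ord_ER_t+a(E,W_t)\le\kappa\,a(E,U_t)\quad\text{for all $t$ and }E.
\]
Let $t$ be good. Theorem \ref{birkar}(2), applied to the transform of $B$, gives $\ord_E\|D_t\|\le a(E,U_t)/(1+\tau)$, with $\tau>0$ independent of $t$. For sufficiently divisible $p$, Lemma \ref{approx} gives $\Gamma\in|pD_t+H_t|$ with
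\[
\ord_E\Gamma\le\Bigl(\frac p{1+\tau}+\kappa\Bigr)a(E,U_t)\quad\text{for all }E.
\]
Fix a rational $\beta$ with $1/(1+\tau)<\beta<1$. For $p$ large, independently of $t$, the pair $(U_t,\frac1{p\beta}\Gamma)$ is klt. For each such $p$ there is a good point at which the sections of $p\cD+H$ commute with base change, and there $\Gamma$ extends to $\cU$. The extended pair has klt fibres over a dense open set $T_p\subset T$.

Let $k_0\subset\bC$ be a countable algebraically closed field over which these data are defined. Choose a smooth curve $C\to T$ passing through a good point $0$ and through a point that is generic over $k_0$. All but countably many points of $C$ map to points generic over $k_0$. The pullback of the family to $C$ satisfies the hypotheses of Proposition \ref{deform}. So for some $t\in T$ generic over $k_0$, there are a multiple $N$ of $n$ and a birational contraction $U_t\dashrightarrow V_t$ onto a normal projective variety such that:
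\begin{itemize}
\item only components of $D_t$ are contracted;
\item $ND_{V_t}$ is Cartier and base point free;
\item the pullback of $D_t$ to a common resolution exceeds that of $D_{V_t}$ by an effective divisor exceptional over $V_t$.
\end{itemize}
These data spread out over a variety dominating $T$. So they exist for all $t$ in a dense open subset of $T$, with the same $N$ and with $(V_t,D_{V_t})$ in a bounded family.

Let $t$ be a good point of this subset. The semiample divisors $D$ on $U$ and $D_{V_t}$ on $V_t$ have the same section ring. So they are pulled back from the same divisor on $M$, and $ND\sim-NK_U$ is base point free. The components of $D$ are vertical. So the general fibre of $f$ is isomorphic in codimension one to the general fibre of $V_t\to M$. The latter is a component of an intersection of $\dim M$ members of $|ND_{V_t}|$, so it has bounded degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
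Combine Theorems \ref{effective} and \ref{rank}.
\end{proof}

\begin{exmp}\label{halphen}
Blow up $\bP^2$ at nine points of a smooth cubic, general subject to the condition that the normal bundle of its strict transform has order $e$. The resulting surfaces $U$ form a bounded set. The system $|-eK_U|$ defines a non-isotrivial genus one fibration, and no smaller multiple of $-K_U$ moves. So Theorem \ref{free} fails without the hypothesis $H^1(Z,\cO_Z)=0$. That hypothesis was used only at the end of the proof of Proposition \ref{deform}.
\end{exmp}

\section{\bf Finiteness of Calabi-Yau fibres}

\begin{prop}\label{reduce}
Let $W\to M_0$ be a projective morphism of maximal variation, with $W$ uniruled and $\dim M_0>0$. Assume that its geometric generic fibre $Z$ is a Calabi-Yau variety. Then $Z$ is isomorphic, as an abstract scheme, to the geometric generic fibre of an admissible contraction $U\to M$ with $U$ rationally connected.
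\end{prop}
\begin{proof}
We may assume that $W$ and $M_0$ are normal and projective. Let $Z_0$ be the generic fibre. A resolution of $W$ has a good minimal model $W_1$ over $M_0$ \cite{Bir12,HX}. Its relative canonical model $M_1$ is birational to $M_0$. By \cite{Amb05}, $K_{W_1}$ is $\bQ$-linearly equivalent to the pullback of $K_{M_1}+\Theta_1$ for a klt pair $(M_1,\Theta_1)$. This divisor is not pseudo-effective, since $W$ is uniruled. So an MMP leads to a Mori fibre space $(M_2,\Theta_2)\to R$.

Resolve the map $W_1\dashrightarrow M_2$ and take a good minimal model $W_2$ over $M_2$. The pullback of $K_{M_1}+\Theta_1$ exceeds that of $K_{M_2}+\Theta_2$ by an effective divisor exceptional over $M_2$. Hence the relative canonical model of $W_2$ is $M_2$, and $K_{W_2}$ is $\bQ$-linearly equivalent to the pullback of $K_{M_2}+\Theta_2$.

The variety $Z_0$ is the ample model of an effective big divisor on the generic fibre of $W_2\to M_2$. Replace $W_2$ by the ample model over $M_2$ of the closure of this divisor. Now $W_2$ is canonical and has generic fibre $Z_0$. Passing to the geometric generic point of $R$, we obtain a contraction $U\to M$ with geometric generic fibre $Z$. By Lemma \ref{field} its variation is still maximal, so it is admissible.

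It remains to show that $U$ is rationally connected. There is a klt pair $(U,B)$ with $K_U+B\sim_\bQ0$. By the decomposition theorem for such pairs \cite[Theorem 1.2]{MW}, there is a quasi-\'etale cover $F\times Q\to U$ with $F$ rationally connected and $K_Q\sim0$. The map to $M$ is defined by the anticanonical class, so it factors through $F$. Hence $Z$ has a quasi-\'etale cover $F_1\times Q$, where $F_1$ is a component of the geometric generic fibre of $F\to M$. By (C2), $F_1$ or $Q$ is a point. If $F_1$ were a point, the variation would be zero by Lemma \ref{field}(2). So $Q$ is a point, and $F$ dominates $U$.
\end{proof}

\begin{lem}\label{descent}
Let $f\colon U\to S$ be as in Theorem \ref{main}, with $U$ rationally connected. Let $X$ be the geometric generic fibre, and let $X_L$ be its model over $L=L(X)$. Then there is a finite group $G$ acting on $X_L$ such that $Z=X_L/G$ satisfies one of the following:
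\begin{enumerate}
\item $Z$ is rationally connected;
\item $X_L\to Z$ is quasi-\'etale, and $Z$ is the geometric generic fibre of a morphism as in Proposition \ref{reduce}.
\end{enumerate}
\end{lem}
\begin{proof}
Let $K=\bC(S)$, with algebraic closure $\Omega$. The group $\Gal(\Omega/K)$ acts semilinearly on $X$. By Lemma \ref{field}(1) it preserves $L$, and its action descends to $X_L$. The field $L$ is algebraic over the fixed field $L_0=L\cap K$.

Choose a model $X_1$ of $X_L$ over a finite extension $L_1$ of $L_0$. Choose a finite Galois extension $K_1$ of $K$, containing $L_1$, over which $X_1$ becomes isomorphic to the generic fibre of $f$ by the given isomorphism. Put $L_2=L\cap K_1$. The finite group $\Gal(K_1/K)$ acts on $X_1\otimes L_2$. The quotient $Z_0$ is a projective variety over $L_0$. We have $Z_0\otimes L=X_L/G$, where $G$ is the image in ${\rm Aut}(X_L)$ of the subgroup fixing $L_2$.

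The function field of $Z_0$ is contained in $\bC(U)$. So $Z_0$ is the generic fibre of a projective morphism $W\to M_0$ with $W$ rationally connected and $\bC(M_0)=L_0$.

If $Z$ is uniruled, then it is rationally connected by (C3). Suppose it is not uniruled. The divisor $K_{X_L}$ is the pullback of $K_Z+\Delta$, where $\Delta$ is the branch divisor. The canonical class of a resolution of $Z$ is pseudo-effective. Since $K_Z+\Delta\equiv0$, this forces $\Delta=0$ and $Z$ to be canonical. So $Z$ is a Calabi-Yau variety. By Lemma \ref{field}, $L(Z)=L$ and $W\to M_0$ has maximal variation. Finally $\dim M_0>0$, since $W$ is uniruled and $Z$ is not.
\end{proof}

We prove the main theorems together with the following version. Its proof does not use Theorem \ref{rank}, Theorem \ref{xu} or \cite{FGSW}.

\begin{thm}\label{betti}
Fix $m$ and $b$. Consider the morphisms in Theorems \ref{main} and \ref{uniruled} whose very general fibre satisfies {\rm(C1)} and has Hodge rank at most $b$. Their general fibres are bounded in codimension one.
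\end{thm}

\begin{proof}[Proof of Theorems \ref{main}, \ref{uniruled} and \ref{betti}]
It suffices to bound the geometric generic fibre $X$. For the first two theorems take $b=B_m$ from Theorem \ref{rank}. If the total space is rationally connected, take $G$ from Lemma \ref{descent} and replace $X$ by $X_L$. In the situation of Theorem \ref{uniruled}, take $G$ trivial. Put $Z=X/G$, with branch divisor $\Delta=\sum(1-1/e_i)\Delta_i$. We first bound $(Z,\Delta)$.

Suppose that $Z$ is rationally connected. By Theorem \ref{birkar}(1), a fixed multiple of $K_Z+\Delta$ is trivial. So the $e_i$ are bounded, and $(Z,\Delta)$ is log bounded in codimension one. By Theorem \ref{xu} it is log bounded.

Otherwise $\Delta=0$. By Proposition \ref{reduce}, $Z$ is a very general fibre of an admissible contraction $U'\to M$ with $U'$ rationally connected. By Lemma \ref{compl}, $\dim U'\le m+b^2$. By Theorem \ref{effective}, $Z$ is bounded in codimension one, and $|-NK_{U'}|$ is free for some $N\ge2$ depending only on $m$ and $b$. For a general member $\Gamma$, the pair $(U',\frac1N\Gamma)$ is klt and $N(K_{U'}+\frac1N\Gamma)\sim0$. By Theorem \ref{xu} it is log bounded. Since $Z$ is a component of an intersection of members of $|\Gamma|$, it is bounded as well.

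Next we bound $|G|$. Remove from $Z$ the singular loci of $Z$ and of $\Supp\Delta$, and let $\Pi$ be the orbifold fundamental group of the remaining pair. It is unchanged under isomorphisms in codimension one. A bounded family of pairs is topologically locally trivial over a finite stratification of its base, so only finitely many groups $\Pi$ occur. The profinite completion of $\Pi$ is an extension of $G$ by $\pi_1^{\text{\'et}}(X_{\rm reg})$, so it is finite by (C1). Hence $|G|$ is bounded.

Let $Z'$ be a bounded variety isomorphic to $Z$ in codimension one, with $Z'=Z$ if Theorem \ref{xu} is used. The normalization $X'$ of $Z'$ in the function field of $X$ is isomorphic to $X$ in codimension one, and it equals $X$ if $Z'=Z$. It is canonical, has $K_{X'}\sim_\bQ0$, and carries an ample Cartier divisor of bounded volume. A bounded multiple of this divisor is very ample \cite{Kol93}. So $X'$ is bounded.
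\end{proof}

\begin{proof}[Proof of Corollary \ref{loci}]
The variety $\{(y,s)\in Y^\circ\times V: s(y)\in\mathcal K\}$ is an affine bundle over $\mathcal K$, so it is rationally connected. Its closure in $Y\times V$ is projective over $V$, with general fibre $X_s$. Apply Theorem \ref{main}.
\end{proof}

\begin{rem}
For $m\ge3$, Corollary \ref{loci} contains the finiteness theorems of \cite{JK,Chen}. Let $X=X_{d_1,\dots,d_c}\subset\bP(a_0,\dots,a_n)$ be general, well-formed and quasismooth, with $\sum d_j=\sum a_i$ and $d_j\ne a_i$ for all $i,j$. Then $X_{\rm reg}$ is simply connected and has no holomorphic $p$-forms for $0<p<m$. So $X\in\mathfrak B_m$.

The class group of $X$ is generated by $\cO_X(1)$, so some $\cO_X(e)$ is very ample of bounded degree. The integer $e$ divides this degree, so it is bounded. This leaves finitely many Hilbert series $\prod(1-t^{d_j})/\prod(1-t^{a_i})$, and each of them determines the weights and the degrees.
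\end{rem}

\end{document}
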